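\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Negative edge lengths and a non-Brownian critical point\\ of random planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $4$-regular planar maps whose edges carry lengths of either sign, with exponential weights, under the constraint that no cycle has negative length. A parameter $\lambda\ge0$ penalizes negative lengths. Equivalently, each quadrangulation is weighted by the Laplace transform of the ground state energy of a spin glass on it. We show that the model is solved by two equilibrium measures coupled by optimal transport, and we classify its critical behavior for all $\lambda$. For small and for large $\lambda$ the perimeter exponent is $5/2$, as in the universality class of the Brownian map. In between there is a critical value of $\lambda$ at which the exponent is the irrational number $1+a=2.5853\ldots$, where $\tan(\pi a)=a\tan(\pi/a)$.
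\end{abstract}

\tableofcontents

\section{Introduction}

This article shows that a simple constraint on edge lengths drives planar maps of bounded degree to a critical point whose exponents differ from those of the Brownian map, and computes these exponents exactly. They are given by a root of a transcendental equation that contains no parameter.

We first describe the model. For $k\ge0$, let $\M_k$ be the set of planar maps with a root vertex $o$ of degree $k$, whose half-edges are numbered $1,\ldots,k$ in clockwise order, and in which all other vertices have degree $4$. These maps are the duals of the rooted quadrangulations with a boundary of length $k$. The set $\M_k$ is empty for odd $k$, and $\M_0$ consists of a single vertex. Let $n(M)$ be the number of vertices of $M$ other than $o$.

Give each edge $e$ of $M$ a real length $x_e$. Let $\mathcal C(M)$ be the cone of all $x=(x_e)$ such that every cycle of $M$, loops included, has nonnegative total length. For $\lambda\ge0$, set
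\begin{equation}\label{defW}
W^\pm_k(g,\lambda)=\sum_{M\in\M_k}\Big(\frac g2\Big)^{n(M)}
\int_{\mathcal C(M)}(\pm1)^{\nu(x)}\prod_e e^{-x_e^+-(1+\lambda)x_e^-}\,dx_e ,
\end{equation}
where $x_e^+,x_e^-\ge0$ are the positive and negative parts of $x_e$, and $\nu(x)$ is the number of negative edges at $o$. Thus $W^+_k$ is the partition function of the model with perimeter $k$. Its signed version $W_k^-$ will tell the phases apart. Let $g_c(\lambda)$ be the radius of convergence of $g\mapsto W_2^+(g,\lambda)$.

There is a second way to read (\ref{defW}). Put independent couplings with density $\frac12e^{-|x|}$ on the edges of the quadrangulation dual to $M$. Let $\tau$ be the sum of the absolute values of the couplings left unsatisfied by a ground state of this Edwards--Anderson spin glass. Then $W_k^+=\sum_M g^{n(M)}E[e^{-\lambda\tau}]$; see Section \ref{secjoin}. In particular, $W_k^+(g,0)$ is the usual generating function of quadrangulations with a boundary.

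The function
\begin{equation}\label{defh}
h(A)=\cot(\pi/A)-A\cot(\pi A)
\end{equation}
increases from $-1/\sqrt3$ to $+\infty$ on $(\frac32,2)$. We let $a=1.5853\ldots$ be its zero, so that
\[
\tan(\pi a)=a\tan(\pi/a).
\]

\begin{theorem}\label{main}
For every $\lambda\ge0$, the number $g_c(\lambda)$ is finite and positive, and there are constants $C_\pm,b_\pm\in(0,\infty)$ such that, as $k\to\infty$ along even integers,
\[
W^\pm_k\big(g_c(\lambda),\lambda\big)\sim C_\pm\,b_\pm^{\,k}\,k^{-\theta_\pm},
\]
where $(\theta_+,\theta_-)$ is one of the three pairs
\[
\mathrm{(I)}\ \ \Big(\frac52,\frac32\Big),\qquad
\mathrm{(II)}\ \ \Big(1+a,\,1+\frac1a\Big),\qquad
\mathrm{(III)}\ \ \Big(\frac52,\frac52\Big).
\]
The values of $\lambda$ of type {\rm(I)} form an open subset of $[0,\infty)$ containing $0$. Those of type {\rm(III)} form an open set containing $[10,\infty)$. Those of type {\rm(II)} form a nonempty compact subset of $(0,10)$.
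\end{theorem}

The number $a$ is irrational. Indeed, if $a=p/q$ in lowest terms, then $i\tan(\pi a)$ belongs to the $q$th cyclotomic field and $ia\tan(\pi/a)$ to the $p$th one. These fields intersect in $\mathbb Q$, which forces $\tan(\pi a)=0$, and this is false.

The condition defining $\mathcal C(M)$ involves all cycles of the map at once, and it is not clear beforehand that the model can be solved. The next result is the basis of our analysis. We write $\HH\rho(x)=\mathrm{p.v.}\int\rho(dx')/(x-x')$.

\begin{theorem}\label{solution}
Let $\lambda>0$, $\kappa=\lambda/2$ and $0<g\le g_c(\lambda)$. The numbers $W_k^\pm(g,\lambda)$ are the moments of two probability measures $\rho_\pm$, whose supports are intervals $[-b_\pm,b_\pm]$. If $S$ is the increasing map that sends $\rho_-$ to $\rho_+$, and $R=S^{-1}$, then in the interior of these intervals
\begin{equation}\label{EL}
2\HH\rho_+(x)=x-gx^3+\kappa\big(x-R(x)\big),\qquad
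2\HH\rho_-(z)=z+\kappa\big(z-S(z)\big).
\end{equation}
Moreover, $S(z)-z$ is an odd power series with nonnegative coefficients.
\end{theorem}

Equations (\ref{EL}) are the Euler--Lagrange equations of a sum of three terms: the logarithmic energy of the quartic matrix model, that of the Gaussian matrix model, and $\kappa/2$ times the squared Wasserstein distance between $\rho_+$ and $\rho_-$.

Let us place these results in context. Le Gall \cite{LG} and Miermont \cite{Mi} proved that large uniform quadrangulations converge to the Brownian map, and \cite{LG} obtained the same limit for triangulations and for regular critical bipartite Boltzmann maps. Universality was later extended to simple maps, odd degrees and prescribed degrees \cite{AA1,AA2,Mar}. Curien and Le Gall \cite{CLG} showed for triangulations that it survives the addition of independent positive edge lengths. At the level of enumeration, the signature of this class is the perimeter exponent $5/2$; see \cite{Cu}. Theorem \ref{main} says that this exponent persists in two open ranges of parameters when negative lengths are allowed, and that it must fail between them.

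Other exponents are known to occur in several ways. They can be imposed through heavy-tailed degrees \cite{LGM}. In the $O(n)$ model, which includes the Ising case, they are equal to $2\pm\frac1\pi\arccos(n/2)$ and come from a linear functional equation \cite{Ko,BBG}. For maps encoded by walks in a quadrant they are read off a covariance matrix, and may be irrational \cite{FNS}. The exponent $a$ has a different origin, since it is selected by a nonlinear problem. In the physics literature, nonstandard edge exponents were derived from nonlinear saddle point equations for matrices coupled by several Itzykson--Zuber integrals \cite{Mig,Mat}. The Wasserstein term may be viewed as a degenerate form of that coupling. Negative lengths on a fixed lattice, with no conditioning, were studied numerically in \cite{MH}. To our knowledge, neither the model (\ref{defW}) nor the exponent $a$ has appeared before. Our results concern partition functions. We do not construct a metric scaling limit, and we do not prove that there is only one value of $\lambda$ of type (II).

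The proof has a combinatorial and an analytic part. The negative edges form a minimal $T$-join. We show that each negative edge at the root leads to a canonical piece of the map, which we call a blossom, and that this piece can be contracted without changing the law of what remains. The deterministic facts behind this are close to Edmonds' theory \cite{EJ} and to Seb\H o's structure theorem \cite{Se}, and we give a direct proof of what we need. The lack of memory of exponential lengths was used in a similar spirit for shortest paths in maps by Ambj\o rn and Budd \cite{AB}. We find that $W^-_k$ is the partition function of Boltzmann maps with self-consistent nonnegative weights, as happens for the gasket of the $O(n)$ model in \cite{BBG}, and Theorem \ref{solution} follows.

In the analytic part, we encode $\rho_+$ and $\rho_-$ by two holomorphic functions $P$ and $Q$. Their arguments satisfy a closed boundary value problem. The main estimate is a maximum principle for this problem: if the two arguments stay away from $\pi/2$ on the supports, then they are at least $\pi(a-1)$ and $\pi/a$. If they do not, the model is of type (I). The number $a$ is thus produced by an inequality, and no power law has to be assumed.

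Section \ref{sec2} contains the combinatorial argument. Section \ref{sec3} proves Theorem \ref{solution} and describes what happens at $g_c(\lambda)$. The main estimate is in Section \ref{sec4}, and the complementary case is treated in Section \ref{sec5}. Section \ref{sec6} proves Theorem \ref{main}, and Section \ref{sec7} lists some problems.

\medskip
\noindent\textsc{Table of notation.}

\smallskip
\noindent\begin{tabular}{ll}
$\kappa$ & $\lambda/2$\\
$\tau(T)$ & minimal length of a $T$-join\\
$\Delta f(x,x')$ & $(f(x)-f(x'))/(x-x')$\\
$\alpha_b$ & arcsine law on $[-b,b]$\\
$U_\pm$ & right-hand sides of (\ref{EL})\\
$G_\pm$, $m_\pm$ & Cauchy transform of $\rho_\pm$, and the factor in (\ref{density})\\
$t$, $s$ & $b_+-x$ and $b_--z$, where $x=S(z)$\\
$P$, $Q$ & holomorphic functions defined in (\ref{defPQ})\\
$c_\pm$, $\chi$ & ratios defined in (\ref{defc})
\end{tabular}

\section{Joins and blossoms}\label{sec2}

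\subsection{From negative lengths to joins}\label{secjoin}

Let $\Gamma$ be a finite connected graph with a root $o$ and positive edge lengths $\ell_e$, and let $T$ be a set of vertices. A \emph{$T$-join} is a set $J$ of edges such that a vertex $v\ne o$ has odd degree in $J$ exactly when $v\in T$. Nothing is required at $o$. We write $|J|$ for the length of $J$ and $\tau(T)$ for the minimal length of a $T$-join. A $T$-join of this length is called optimal. We say that $\ell$ is \emph{generic} if the $\ell_e$ are linearly independent over $\mathbb Q$. The optimal join is then unique.

If $J$ is a $T$-join, the other $T$-joins are the sets $J\triangle C$ where $C$ is an edge-disjoint union of cycles. Hence a vector $x$ with nonzero entries has no negative cycle if and only if $J=\{e:x_e<0\}$ is optimal for the lengths $\ell_e=|x_e|$, where $T$ is the set of vertices $v\neq o$ of odd degree in $J$. Also $\nu(x)$ has the parity of $\#T$. Therefore
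\begin{equation}\label{WT}
W_k^\pm=\sum_{M\in\M_k}\ \sum_{T\not\ni o}\Big(\frac g2\Big)^{n(M)}(\pm1)^{\#T}\,E\big[e^{-\lambda\tau(T)}\big],
\end{equation}
where the $\ell_e$ are independent exponential variables with mean $1$.

For the spin glass of the introduction, the set $T$ of frustrated inner faces is uniformly distributed and independent of the absolute values of the couplings. The possible sets of unsatisfied edges are dual to the $T$-joins \cite{BMRU}. This justifies the second description of $W_k^+$.

\subsection{Blossoms}

We now view $\Gamma$ as a metric graph. For any finite subset $A$ of $\Gamma$, we define $A$-joins and $\tau(A)$ after declaring the points of $A$ to be vertices. We write $T+y+z$ for $T\triangle\{y\}\triangle\{z\}$, and we put
\[
\tau_0=\tau(T),\qquad p(z)=\tau(T+z).
\]
The function $z\mapsto\tau(T+y+z)$ is continuous and piecewise linear with slopes $\pm1$. At a point of an edge $e$ at distance $r$ from one of its ends,
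\begin{equation}\label{tent}
p=\min(L+r,\ L'+\ell_e-r),
\end{equation}
where each of $L,L'$ is either infinite or the length of a set of edges not containing $e$. In particular, $p$ is concave on each edge.

\begin{lemma}\label{exchange}
If $y$ and $z$ are connected by a path on which $p\le\theta$, then
\[
\tau(T+y+z)\ge p(y)+p(z)+\tau_0-2\theta .
\]
\end{lemma}

\begin{proof}
Let $z$ move along the path, and set $f(z)=\tau(T+y+z)-p(z)$. We must show that $f\ge\tau_0+p(y)-2\theta$. This holds at $z=y$, where $f=\tau_0-p(y)$. Since $f$ is continuous and piecewise linear, it is enough to check the inequality at points $z\ne y$ inside edges where both terms of $f$ are differentiable and $f'\ne0$.

Let $J_1$ and $J_2$ be optimal for $T+y+z$ and $T+z$. Each of them leaves $z$ in one direction, and the corresponding term has slope $-1$ in this direction. This direction is therefore the same for all optimal joins of a given set. Since $f'\ne0$, the joins $J_1$ and $J_2$ leave $z$ in opposite directions. So $J_1\triangle J_2$ passes through $z$. It is an edge-disjoint union of cycles and of a path from $y$ to $o$.

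If $z$ were on one of the cycles $C$, then $J_1\triangle C$ and $J_2\triangle C$ would have total length $|J_1|+|J_2|$, so both would be optimal. This is impossible, because $J_2\triangle C$ leaves $z$ in the wrong direction. Hence $z$ is on the path. Let $\gamma$ be the part of this path between $y$ and $z$. Then $J_1\triangle\gamma$ is a $T$-join, $J_2\triangle\gamma$ is a $(T+y)$-join, and their total length is $|J_1|+|J_2|$. It follows that $f(z)\ge\tau_0+p(y)-2p(z)$, which is enough.
\end{proof}

We say that $(\Gamma,T)$ is a \emph{blossom} if $\Gamma\setminus\{o\}$ is nonempty and connected, and $p<\tau_0$ on this set. The edges of a blossom at $o$ are called its \emph{legs}. None of them is a loop.

\begin{lemma}\label{blossom}
In a blossom, the following properties hold.
\begin{itemize}
\item[(i)] If $z\ne o$, no optimal $(T+z)$-join reaches $o$.
\item[(ii)] Every optimal $T$-join uses exactly one leg, and every leg is used by some optimal $T$-join.
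\end{itemize}
\end{lemma}

\begin{proof}
Let $y$ be the point at a small distance $\delta$ from $o$ on a given leg. Then $p(y)=\tau_0-\delta$. If $z\ne o$ is fixed and $\delta$ is small enough, $y$ and $z$ are connected by a path on which $p\le\tau_0-\delta$. Lemma \ref{exchange} gives $\tau(T+y+z)\ge p(z)+\delta$. If an optimal $(T+z)$-join contained the segment $[o,y]$, we would have $\tau(T+y+z)\le p(z)-\delta$. This proves (i).

Adding $[o,y]$ to an optimal $(T+y)$-join gives an optimal $T$-join, which by (i) uses the given leg and no other. So $\#T$ is odd, and every $T$-join uses at least one leg. If an optimal $T$-join uses the given leg, removing $[o,y]$ leaves an optimal $(T+y)$-join, and (i) shows that no other leg is used.
\end{proof}

\subsection{Contracting a blossom}

For a word $\omega\in\{0,1\}^k$, let $V_\omega$ be the contribution to $W_k^+$ in (\ref{WT}) of the event that the $i$th half-edge at $o$ belongs to the optimal join if and only if $\omega_i=1$. This formal series in $g$ is invariant under cyclic shifts of $\omega$. Write $V_j=V_{0^j}$.

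\begin{proposition}\label{contract}
There is an odd series $\psi(y)=\sum_j\psi_jy^j\in g\R_+[y][[g]]$, with $\psi_3\neq0$, such that for every word $\omega$,
\[
V_{1\omega}=\sum_j\psi_j\,V_{0^j\omega}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: cutting.} Let $\Gamma$ be the metric graph of a map $M$ with generic lengths. Suppose that the first edge $e$ at $o$ belongs to the optimal $T$-join $J$. Then $p$ decreases with slope $-1$ along all of $e$. Let $D$ be the component of $\{p<\tau_0\}$ containing the interior of $e$.

By genericity, $p\ne\tau_0$ at all vertices other than $o$. The same holds at a maximum of $p$ inside an edge $e'$, where $2p=L+L'+\ell_{e'}$ by (\ref{tent}). Hence $\partial D$ consists of $o$ and of finitely many points inside edges, each having $D$ on one side only. Glue all points of $\partial D$ to $o$. The resulting graph $\Gamma'$ is the union of $\Gamma_1=D\cup\{o\}$ and of a graph $\Gamma_2$, which meet only at $o$. Let $p'$ be the analog of $p$ for $\Gamma'$.

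We claim that $p'=p$ on $D\cup\{o\}$. Clearly $p'\le p$. Conversely, let $z\in D\cup\{o\}$ and let $J'$ be a $(T+z)$-join of $\Gamma'$. In $\Gamma$, the set $J\triangle J'$ is an edge-disjoint union of cycles, of paths between points of $\partial D$ and, if $z\ne o$, of one path from $z$ to $\partial D$. The difference $|J'|-|J|$ is the sum over these pieces $\gamma$ of $|J\triangle\gamma|-|J|$. For a cycle this quantity is nonnegative. By Lemma \ref{exchange} with $\theta=\tau_0$, it is nonnegative for a path between points of $\partial D$, and at least $p(z)-\tau_0$ for the path starting from $z$. So $|J'|\ge p(z)$, and the claim follows.

Consequently, $J\cap\Gamma_1$ and $J\cap\Gamma_2$ are optimal in $\Gamma_1$ and $\Gamma_2$, and $\Gamma_1$ is a blossom. By Lemma \ref{blossom}, $J\cap\Gamma_1$ uses no leg other than $e$. A half-edge of $\Gamma$ at $o$ along which $p$ decreases belongs to $J$, so $e$ is the only one contained in $D$. Since $J$ is a union of whole edges of $\Gamma$, the join $J\cap\Gamma_2$ avoids the half-edges created by the cut.

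\emph{Step 2: gluing.} Conversely, take a blossom $\Gamma_1$ with a distinguished leg $e$. Take a rooted graph $\Gamma_2$ with one marked half-edge at $o$ for each of the other legs, and with an optimal join $J_2$ that avoids the marked half-edges. Identify the two roots, then detach each leg other than $e$ and its marked half-edge from the root, and glue them together. This gives a graph $\Gamma$ of which $\Gamma'=\Gamma_1\cup\Gamma_2$ is a quotient.

Let $J_1$ be an optimal join of $\Gamma_1$ whose only leg is $e$. Then $J_1\cup J_2$ is optimal in $\Gamma'$ and is a join of $\Gamma$, so it is optimal in $\Gamma$. By Lemma \ref{blossom}(i), we have $p<\tau_0$ on $\Gamma_1\setminus\{o\}$. At the gluing points, $p\ge p'=\tau_0$. So Step 1 applied to $\Gamma$ recovers $\Gamma_1$ and $\Gamma_2$.

\emph{Step 3: weights.} Fix the combinatorial types of $\Gamma_1$ and $\Gamma_2$, and the set $T$. Let $\ell^1$ be the lengths of the edges of $\Gamma_1$ that are not legs. Let $r_0,\ldots,r_m$ be the lengths of the legs, with $r_0=\ell_e$, and let $\ell^2$ be the lengths in $\Gamma_2$. By Lemma \ref{blossom}(ii), $r_i+L_i$ does not depend on $i$, where $L_i$ is the minimal length needed to complete the $i$th leg into a join without using other legs. Since $L_i$ is a function of $\ell^1$, the lengths $r_1,\ldots,r_m$ are functions of $(\ell^1,r_0)$.

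The edge lengths of $\Gamma$ are $\ell^1$, $r_0$, and the coordinates of $\ell^2$, each increased by at most two of the $r_i$. So the change of variables from $(\ell^1,r_0,\ell^2)$ to these lengths preserves Lebesgue measure. The total length and $\tau_0$ are both additive over $\Gamma_1$ and $\Gamma_2$. The integral over lengths thus factorizes, and the factor coming from $\Gamma_1$ is
\[
w(\Gamma_1)=\int \mathbf 1_{\{\Gamma_1\text{ is a blossom}\}}\,
e^{-\mathrm{length}(\Gamma_1)-\lambda\tau_0(\Gamma_1)}\,d\ell^1dr_0\in[0,1].
\]

\emph{Step 4: planarity.} The set $D$ is a connected plane map with dangling legs. Call outer the face in which $e$ dangles. When $D$ is contracted to a point, the content of any other face $f$, with $j_f$ legs, becomes an element of $\M_{j_f}$ (we number the legs by some fixed rule). If the outer face has $j$ legs besides $e$, its content becomes a map whose root has these $j$ half-edges followed by those described by $\omega$. Any choice of such maps gives back exactly one map $M$. The graph $\Gamma_2$ is the union of these maps, glued at their roots, so its weight is the product of their weights. This proves the formula, with
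\[
\psi_j=\sum\Big(\frac g2\Big)^{n(\Gamma_1)}w(\Gamma_1)\prod_fV_{j_f},
\]
where the sum is over the plane types of $(\Gamma_1,T\cap\Gamma_1)$ with $j$ outer legs besides $e$.

The total number of legs is even and $V_i=0$ for odd $i$, so $\psi$ is odd. The blossom with one vertex and four legs contributes $g/(8+2\lambda)$ to $\psi_3$.
\end{proof}

\subsection{Tutte equations}

\begin{proposition}\label{tutte}
There is an odd series $S(z)=z+\sum_m\sigma_mz^m$, with $S-z\in g\R_+[z][[g]]$ and $\sigma_3\ne0$, that has the following property. Let $\LL$ be the $\R[[g]]$-linear form on $\R[z][[g]]$ defined by $\LL(z^k)=W_k^-$. Then $\LL(S^k)=W_k^+$, and for every $k\ge1$,
\begin{align}
W_k^++\kappa\,\LL\big((S-z)S^{k-1}\big)&=\sum_{i+j=k-2}W_i^+W_j^++gW_{k+2}^+,\label{T+}\\
W_k^--\kappa\,\LL\big((S-z)z^{k-1}\big)&=\sum_{i+j=k-2}W_i^-W_j^-.\label{T-}
\end{align}
\end{proposition}

\begin{proof}
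Define a linear form $\LL$ by $\LL(y^j)=V_j$. Apply Proposition \ref{contract} to each letter $1$ in turn. If $\omega$ has $i$ letters $0$ and $j$ letters $1$, we get $V_\omega=\LL(y^i\psi^j)$. Hence $W_k^\pm=\LL((y\pm\psi)^k)$. Take $z=y-\psi(y)$ as a new variable. Then $y=z+\psi(y)$ is an odd series in $z$ with nonnegative coefficients, and we set $S=y+\psi(y)=z+2\psi(y)$.

Let $e$ be the first edge at $o$. The derivative of $\tau(T)$ with respect to $\ell_e$ is $\mathbf 1_{\{e\in J\}}$ almost everywhere. An integration by parts gives
\[
E\big[(1+\lambda\mathbf 1_{\{e\in J\}})e^{-\lambda\tau(T)}\big]=E\big[e^{-\lambda\tau(T)}\big|_{\ell_e=0}\big].
\]
Sum this identity as in (\ref{WT}). The left-hand side gives $W_k^\pm\pm\lambda\LL(\psi\,(y\pm\psi)^{k-1})$. On the right-hand side, if $e$ is a loop, the map splits into two maps, and we get $\sum W_i^\pm W_j^\pm$. Otherwise, contracting $e$ gives an arbitrary element of $\M_{k+2}$. The vertex absorbed by the root may or may not belong to $T$, which yields the factor $\frac g2(1\pm1)$.
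\end{proof}

\section{Two coupled equilibrium measures}\label{sec3}

When $\lambda=0$, the numbers $W_k^-$ are the moments of the semicircle law, by (\ref{T-}). In this case it is classical that $g_c=1/12$ and $\theta_+=5/2$; see \cite{Cu}. So $0$ is of type (I), and $g_c(\lambda)\ge1/12$ for every $\lambda$. From now on $\lambda>0$, unless otherwise stated.

\subsection{Proof of Theorem \ref{solution}}

Equation (\ref{T-}) is Tutte's equation for bipartite maps with weight $q_j=\kappa\sigma_{2j-1}$ per face of degree $2j$. Its formal solution is unique. So $W_k^-$ is the partition function of such maps with a boundary of length $k$, and in particular it has nonnegative coefficients.

Then (\ref{T+}) gives $gW^+_{k+2}\le(1+\kappa)W_k^+$ for $k\ge2$. Gluing two maps at their roots gives $(W_2^+)^2\le W_4^+$. Hence, for $0<g<g_c$ and even $k$,
\[
1\le W_k^-\le W_k^+\le\big((1+\kappa)/g\big)^{k/2}.
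\]
It follows that $g_c<\infty$ and that these bounds also hold at $g_c$. Fix $g\in(0,g_c]$. The $\sigma_m$ are finite, because $W_2^+=\LL(S^2)$.

We use the following standard consequence of the Bouttier--Di Francesco--Guitter bijection \cite{BDG}; see \cite[Chapter 3]{Cu}. Set
\[
u(r)=r-\sum_{j\ge1}q_j\binom{2j-1}{j}r^j .
\]
If the partition functions are finite, the equation $u(r)=1$ has a smallest positive solution $r_0$, and
\[
W^-_{2j}=\binom{2j}{j}\int_0^{r_0}r^ju'(r)\,dr .
\]
The function $u'$ is concave and decreasing, and it is positive on $[0,r_0)$. The last formula expresses the $W_k^-$ as the moments of a mixture $\rho_-$ of arcsine laws. With $b_-=2\sqrt{r_0}$, its density is
\begin{equation}\label{density}
\rho_-(z)=\frac{m_-(z)}{2\pi}\sqrt{b_-^2-z^2},\qquad
m_-(z)=\int_0^1u'\Big(\frac{z^2+r^2(b_-^2-z^2)}4\Big)dr .
\end{equation}
Thus $m_-$ is positive and analytic on $(-b_-,b_-)$. It is a concave decreasing function of $z^2$, and $m_-(b_-)=u'(r_0)\ge0$. Since $\rho_-$ has mass $1$, we have $m_-(0)\ge4/b_-^2$, and concavity gives
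\begin{equation}\label{lower}
\rho_-(z)\ge\frac2{\pi b_-}\big(1-z^2/b_-^2\big)^{3/2}.
\end{equation}

The inequality $u'(r_0)\ge0$ implies $\sum\sqrt m\,\sigma_mb_-^m<\infty$. So $S$ is $\frac12$-H\"older continuous on $[-b_-,b_-]$. We also have $S'\ge1$, and $S$ is convex on $[0,b_-]$. Let $b_+=S(b_-)$, $R=S^{-1}$, and let $\rho_+$ be the image of $\rho_-$ under $S$. It has moments $W_k^+$. Its density is bounded, and is positive and analytic on $(-b_+,b_+)$.

Let $U_\pm$ be the right-hand sides of (\ref{EL}), and let $G_\pm(x)=\int\rho_\pm(dx')/(x-x')$. Multiplying (\ref{T+}) and (\ref{T-}) by $x^{-k}$ and summing, we get
\[
\int\frac{U_\pm(x')}{x-x'}\,\rho_\pm(dx')=G_\pm(x)^2 .
\]
The imaginary parts of the boundary values give (\ref{EL}). \qed

\subsection{The functions $P$ and $Q$}

Map the complement of $[-b_\pm,b_\pm]$ conformally onto the unit disk. There $2G_\pm$ has a bounded imaginary part, and its real part has H\"older continuous boundary values $U_\pm$. So it is given by the Schwarz integral, and by Privalov's theorem it is continuous up to the boundary. Explicitly, with $b=b_\pm$,
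\begin{equation}\label{schwarz}
2G_\pm(x)=\sqrt{x^2-b^2}\int\frac{U_\pm(x')}{x-x'}\,\alpha_b(dx').
\end{equation}
It follows that $2\pi\rho_\pm(x)=m_\pm(x)\sqrt{b^2-x^2}$, where $m_\pm(x)=\int\Delta U_\pm(x,x')\alpha_b(dx')$. In particular,
\begin{equation}\label{m+}
m_+(x)=1+\kappa-g\Big(x^2+\frac{b_+^2}2\Big)-\kappa\int\Delta R(x,x')\,\alpha_{b_+}(dx').
\end{equation}
By symmetry, we may replace $\Delta R(x,x')$ here by $(xR(x)-x'R(x'))/(x^2-x'^2)$. Since $R$ is concave on $[0,b_+]$, the function $xR(x)$ is concave in $x^2$: its derivative with respect to $x^2$ is $\frac12(R(x)/x+R'(x))$. So the integral in (\ref{m+}) is nonincreasing in $|x|$, and
\begin{equation}\label{upper}
m_+(x)\le m_+(b_+)+g(b_+^2-x^2).
\end{equation}

For $w$ in the closed upper half-plane, define
\begin{equation}\label{defPQ}
\begin{aligned}
P(w)&=(1+\kappa)x-gx^3-\kappa b_--2G_+(x),&\qquad x&=b_++w,\\
Q(w)&=(1+\kappa)z-\kappa b_+-2G_-(z),& z&=b_-+w .
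\end{aligned}
\end{equation}
For corresponding points $z$ and $x=S(z)$ of the two supports, we always write $t=b_+-x$ and $s=b_--z$. Theorem \ref{solution} then takes the form
\begin{equation}\label{bv}
P(-t)=-\kappa s+2\pi i\rho_+(x),\qquad Q(-s)=-\kappa t+2\pi i\rho_-(z),\qquad \rho_+(x)\,dt=\rho_-(z)\,ds .
\end{equation}
In particular, $P(0)=Q(0)=0$. Adding these two equations gives $gb_+^3<b_++b_-$, so that
\begin{equation}\label{gb}
gb_+^2<2 .
\end{equation}
Since $b_+$ is nondecreasing in $g$ and $g_c\ge1/12$, we always have $b_-\le b_+\le\sqrt{24}$.

The function $P$ is strictly concave on $[0,\infty)$. For $w>0$, formula (\ref{schwarz}) gives
\[
P(w)=\sqrt{x^2-b_+^2}\,\Big(1+\kappa-g\Big(x^2+\frac{b_+^2}2\Big)-\kappa\int\frac{b_--R(x')}{x-x'}\,\alpha_{b_+}(dx')\Big),
\]
and a similar expression for $Q$. Hence, for $w>0$,
\begin{equation}\label{PQbounds}
P(w)\ge\sqrt{x^2-b_+^2}\,\big(m_+(b_+)-g(x^2-b_+^2)\big),\qquad Q(w)\le(1+\kappa)\sqrt{z^2-b_-^2}.
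\end{equation}

\subsection{The radius of convergence}

Call $g\in(0,g_c]$ \emph{regular} if the radius of convergence of $S$ exceeds $b_-$ and $m_-(b_-)>0$. Every $g<g_c$ is regular. Indeed, $q_j(g)\le(g/g_c)q_j(g_c)$, so that $r_0(g)<r_0(g_c)$. The proof of the next lemma uses a linearization familiar from the transport approach to random matrices \cite{BFG}.

\begin{lemma}\label{ift}
If $g_0$ is regular, then $g_0<g_c$. Moreover, $|\partial_gW_k^\pm(g_0,\lambda)|$ is bounded by a constant depending only on $k$.
\end{lemma}

\begin{proof}
Since $\rho_-=S'\cdot\rho_+\circ S$, the function $m_+$ is holomorphic near $[-b_+,b_+]$ and positive on this interval. Choose a thin open ellipse $\Omega$ around $[-b_-,b_-]$ whose closure lies in the disk of convergence of $S$, and such that $\Re S'>1/2$ and $m_+\circ S\ne0$ on this closure. Let $E_0$ be the Banach space of bounded odd holomorphic functions on $\Omega$ that are real on the real axis. Let $E$ be the Banach space of those with a bounded derivative. The inclusion of $E$ in $E_0$ is compact.

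For $\tilde S$ close to $S$ in $E$, put $\tilde U=(1+\kappa)z-\kappa\tilde S$. Let $\tilde b$ be the solution close to $b_-$ of $\frac12\int z\tilde U(z)\,\alpha_{b}(dz)=1$. For $\tilde S=S$ this equation reads $u(b^2/4)=1$, and $u'(r_0)>0$, so $\tilde b$ is an analytic function of $\tilde S$. Formula (\ref{schwarz}) then defines a probability measure $\tilde\rho_-$ on $[-\tilde b,\tilde b]$ with $2\HH\tilde\rho_-=\tilde U$. Set
\[
\Xi(\tilde S,g)(z)=\tilde S'(z)\big((1+\kappa)\tilde S(z)-g\tilde S(z)^3-\kappa z\big)-\tilde U(z)-2\int\partial_z\log\Delta\tilde S(z,z')\,\tilde\rho_-(dz').
\]
This is an analytic map with values in $E_0$. Let $\tilde\rho_+$ be the image of $\tilde\rho_-$ under $\tilde S$. On $(-\tilde b,\tilde b)$, the ratio $\Xi/\tilde S'$ is the difference between the two sides of the first equation in (\ref{EL}), written for $\tilde\rho_+$ at the point $\tilde S(z)$. We show that the differential $D$ of $\Xi$ in $\tilde S$, at $(S,g_0)$, is invertible.

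\emph{Step 1: the index is zero.} The terms of $D\eta$ that are products of $\eta$ with a bounded function are compact. So is the term coming from the variation of $\tilde\rho_-$, which depends only on $\eta$ in a smaller ellipse. Writing $\eta=f\circ S$, we find that, up to a compact operator,
\[
D\eta=S'\cdot(Lf)'\circ S,\qquad Lf(x)=U_+(x)f(x)-2\int\Delta f(x,x')\,\rho_+(dx').
\]
By (\ref{schwarz}), $U_+-2G_+=m_+\sqrt{x^2-b_+^2}$. This gives $Lf=L_0(m_+f)$, where
\[
L_0f(x)=xf(x)-\frac1\pi\int_{-b_+}^{b_+}\Delta f(x,x')\sqrt{b_+^2-x'^2}\,dx' .
\]
The operator $L_0$ sends the Chebyshev polynomials of the second kind of $[-b_+,b_+]$ to $b_+$ times those of the first kind. Modulo constants, its inverse is $f\mapsto\int\Delta f(\cdot,x')\alpha_{b_+}(dx')$. Both operators are bounded on the space of holomorphic functions on $S(\Omega)$ with a bounded derivative, and by Runge's theorem they remain inverse to each other there. So $D$ is a compact perturbation of an isomorphism from $E$ onto $E_0$.

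\emph{Step 2: an energy identity.} Suppose that $\Xi(S+\varepsilon\eta,g_0+\varepsilon\dot g)=o(\varepsilon)$. Let $M_\pm$ be the derivatives at $\varepsilon=0$ of the distribution functions of $\tilde\rho_\pm$. Each is of the form $M(b\cos\theta)=\sum_{n\ge1}\mu_n\sin n\theta$, with rapidly decreasing coefficients, and
\[
\EE(M):=\int M\cdot\HH M'\,dx=\frac{\pi^2}2\sum_nn\mu_n^2 .
\]
Differentiating the two equations (\ref{EL}) and the relation between the distribution functions gives
\[
2\HH M_-'=-\kappa\eta,\qquad (2\HH M_+')\circ S=-\dot gS^3+\kappa\eta/S',\qquad M_-=M_+\circ S+\eta\cdot\rho_+\circ S .
\]
Multiply the first equation by $M_-$ and the second by $S'\cdot M_+\circ S$, then add and integrate:
\begin{equation}\label{energy}
2\EE(M_+)+2\EE(M_-)+\kappa\int\eta^2\,\rho_+\circ S\,dz=-\dot g\int x^3M_+(x)\,dx .
\end{equation}
With $\dot g=0$, this shows that $D$ is injective, hence invertible.

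\emph{Step 3: conclusion.} The implicit function theorem gives a locally unique solution of $\Xi=0$, analytic in $g$ near $g_0$. As $g\uparrow g_0$, the series $S$ at parameter $g$ converges in $E$ to the series at $g_0$, by monotone convergence of the coefficients. So it coincides with this solution. Hence $W_2^+=\int S^2d\rho_-$ extends analytically to a neighborhood of $g_0$, and $g_0<g_c$ by Pringsheim's theorem.

With $\dot g=1$, the right-hand side of (\ref{energy}) is at most an absolute constant times $\EE(M_+)^{1/2}$, because $b_+\le\sqrt{24}$. So $\EE(M_\pm)$ is bounded by an absolute constant. This bounds $\partial_gW_k^\pm=-k\int x^{k-1}M_\pm\,dx$.
\end{proof}

\begin{proposition}\label{critical}
At $g=g_c$ we have $m_+(b_+)=0$. Consequently, $\rho_+(x)=O(t^{3/2})$.
\end{proposition}

\begin{proof}
The second assertion follows from the first one and (\ref{upper}). Suppose that $m_+(b_+)>0$ at $g_c$. Since $0\le\Delta R\le1$, dominated convergence in (\ref{m+}) shows that $m_+(b_+)$ is bounded below for $g<g_c$ close to $g_c$. The constants below do not depend on such $g$.

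Let $r>b_-$ be the radius of convergence of $S$ at parameter $g$. Put $\zeta=z-b_-$ and $\xi=S(z)-b_+$. By (\ref{bv}),
\begin{equation}\label{ode}
\big(P(\xi)-\kappa\zeta\big)\frac{d\xi}{d\zeta}=Q(\zeta)-\kappa\xi
\end{equation}
on the support of $\rho_-$. By analytic continuation through the upper half-plane, (\ref{ode}) also holds for $b_-<z<r$, where $\xi\ge\zeta>0$. By (\ref{PQbounds}), there is $\delta>0$ such that $P(\xi)-\kappa\zeta\ge\delta\sqrt\xi$ as long as $\xi\le\delta$. In this range, (\ref{ode}) and the bound on $Q$ give $\xi\le K\zeta$ for some constant $K$.

If $r\le b_-+\delta/(2K)$, then $\xi$ has a limit in $(0,\delta/2]$ as $z\uparrow r$, and the differential equation is nonsingular at the limit point. So $S$ extends analytically to a neighborhood of $r$, which contradicts Pringsheim's theorem. Hence $S(b_-+\delta/(2K))\le b_++\delta$.

Letting $g\uparrow g_c$, we find that the radius of convergence of $S$ exceeds $b_-$ at $g_c$ as well. The relation $\rho_-=S'\cdot\rho_+\circ S$ then gives $m_-(b_-)>0$. So $g_c$ is regular, which contradicts Lemma \ref{ift}.
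\end{proof}

In the rest of the paper, $g=g_c(\lambda)$.

\begin{lemma}\label{continuity}
The measure $\rho_-$ and the number $b_-$ are continuous functions of $\lambda\in[0,\infty)$. The measure $\rho_+$, the number $b_+$ and, for each $w>0$, the number $P(w)$ are continuous functions of $\lambda\in(0,\infty)$.
\end{lemma}

\begin{proof}
Let $\lambda<\lambda'$ and $\vartheta=(1+\lambda')/(1+\lambda)$. Since $\mathcal C(M)$ is a cone, the integral in (\ref{defW}) for $W^+$ at parameter $\lambda$ lies between its value at $\lambda'$ and $\vartheta^{\#\text{edges}}$ times this value. Hence $g_c(\lambda)\le g_c(\lambda')\le\vartheta^2g_c(\lambda)$, and $W_k^\pm$ is continuous on $\{g<g_c(\lambda)\}$. By the uniform bound in Lemma \ref{ift}, continuity extends to $g=g_c(\lambda)$. This gives weak continuity of the measures. The continuity of $b_-$ then follows from (\ref{lower}).

Let $\lambda_n\to\lambda>0$. Weak convergence gives $\liminf b_+(\lambda_n)\ge b_+(\lambda)$. Suppose that $b_+(\lambda_n)\to b>b_+(\lambda)$ along a subsequence. On the interval $(b_+(\lambda),b)$, the maps $R$ then converge to the constant $b_-(\lambda)$, by (\ref{lower}). Pass to the limit in the first equation of (\ref{EL}), in the sense of distributions on this interval. We find that $P$ vanishes on $(0,b-b_+(\lambda))$, which contradicts its strict concavity. So $b_+$ is continuous, and therefore so is $P(w)$.
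\end{proof}

\section{The main estimate}\label{sec4}

At corresponding interior points of the supports, define
\begin{equation}\label{defc}
c_+=\frac{\kappa s}{2\pi\rho_+(x)},\qquad c_-=\frac{\kappa t}{2\pi\rho_-(z)},\qquad \chi=\frac{d\log s}{d\log t}.
\end{equation}
By (\ref{bv}), the arguments of $P(-t)$ and $Q(-s)$ belong to $(\pi/2,\pi)$, their cotangents are $-c_+$ and $-c_-$, and
\begin{equation}\label{chi}
\chi=c_-/c_+ .
\end{equation}
The functions $c_\pm$ are positive and continuous, and tend to $\infty$ at the left ends of the supports. For $t\le b_+$, the function $s$ is convex in $t$, so that $\chi\ge1$. Hence $\inf c_+>0$ implies $\inf c_->0$.

\begin{proposition}\label{estimate}
Suppose that $\inf c_+>0$. Then $Q(w)/w^{1/a}$ is nondecreasing on $(0,\infty)$. If in addition $P<0$ on $(0,\infty)$, then $-P(w)/w^a$ is nondecreasing on $(0,\infty)$.
\end{proposition}

A Pick function is a holomorphic function on the upper half-plane with a nonnegative imaginary part. It is nondecreasing on every interval where its boundary values are real. We need the following form of Hopf's lemma.

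\begin{lemma}\label{hopf}
Let $f$ be a Pick function that is positive on $(0,\infty)$ and negative on $(-\infty,-d)$, and that extends analytically across $(-d,0)$ without zeros. Suppose that $\arg f(w)\to\pi$ as $w\downarrow-d$, and that
\[
\inf_{(-d,0)}\arg f=\pi\beta\quad\text{with }\beta\in(0,1).
\]
Then $f(w)/w^{\beta'}$ is nondecreasing on $(0,\infty)$ for every $\beta'\le\beta$. Moreover, there is a sequence of points of $(-d,0)$ along which
\[
\arg f\to\pi\beta,\qquad \Im\frac{wf'}f\to0,\qquad \limsup\,\Re\frac{wf'}f\le\beta .
\]
\end{lemma}

\begin{proof}
A harmonic function on the upper half-plane that is bounded below, and has nonnegative boundary values outside a finite set, is nonnegative. So $\log f-\beta'\log w$ is a Pick function, which proves the first assertion.

The function $H(w)=\log|1+i/w|$ is nonnegative on the closed upper half-plane and tends to $\infty$ at $0$. For small $\varepsilon>0$, the function $\arg f+\varepsilon H$ therefore attains its minimum $\pi\beta_\varepsilon$ over the negative axis at some $w_\varepsilon\in(-d,0)$. We have $\beta_\varepsilon\to\beta$ and $\arg f(w_\varepsilon)\to\pi\beta$ as $\varepsilon\to0$. The function
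\[
\Phi(w)=\log f(w)-\beta_\varepsilon\log w+i\varepsilon\log(1+i/w)
\]
is a Pick function, and it is real at $w_\varepsilon$. Hence $\Phi'(w_\varepsilon)$ is real and nonnegative. Multiplying by $w_\varepsilon<0$, we see that $wf'/f$ at $w_\varepsilon$ is within $\varepsilon/|w_\varepsilon+i|\le\varepsilon$ of a real number not exceeding $\beta_\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{estimate}]
Define $A\in(\frac32,2)$ and $B\in(\frac12,1)$ by
\[
\underline c_+:=\inf c_+=-\cot\pi A,\qquad \underline c_-:=\inf c_-=-\cot\pi B .
\]
We will use the following identity, valid on the real axis:
\begin{equation}\label{reid}
\frac{w(\Re f)'}{\Re f}=\Re\frac{wf'}f-\frac{\Im f}{\Re f}\,\Im\frac{wf'}f .
\end{equation}

The function $Q$ is a Pick function, with $Q(0)=0$ and $Q(-2b_-)=-2\kappa b_+<0$. So Lemma \ref{hopf} applies to $Q$, with $\beta=B$. By (\ref{bv}) and (\ref{chi}), the left-hand side of (\ref{reid}) for $f=Q$ is $1/\chi=c_+/c_-$. Along the sequence given by the lemma we have $c_-\to\underline c_-$, and we get
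\begin{equation}\label{ineqB}
\underline c_+\le B\,\underline c_- .
\end{equation}

To treat $P$, we remove two of its real zeros. Let $w_0\ge0$ be its largest zero. Since $P(-2b_+)=-2\kappa b_-<0$ and $P(-\infty)=+\infty$, there is also a zero $w_1<-2b_+$. Set
\[
F(w)=-\frac{P(w)}{(w-w_0)(w-w_1)} .
\]
Then $-F$ is a second divided difference of $P$. Writing $y=x'-b_+$, we obtain
\[
F(w)=gw+\text{a real constant}+2\int\frac{\rho_+(dx')}{(w_0-y)(y-w_1)(y-w)} .
\]
So $F$ is a Pick function. It is positive on $(0,\infty)$, by the concavity of $P$. It is negative at $-2b_+$, hence also to the left of this point. On $(-2b_+,0)$ it has the same argument as $P$. Thus Lemma \ref{hopf} applies to $F$, with $\beta=A-1$. On $(-2b_+,0)$,
\[
\frac{wP'}P=\frac{wF'}F+\frac w{w-w_0}+\frac w{w-w_1},
\]
and the sum of the last two terms is real and at most $1$. The left-hand side of (\ref{reid}) for $f=P$ is $\chi=c_-/c_+$. We get
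\begin{equation}\label{ineqA}
\underline c_-\le A\,\underline c_+ .
\end{equation}

Inequalities (\ref{ineqB}) and (\ref{ineqA}) imply $AB\ge1$. Therefore
\[
-A\cot\pi A\ge-\cot\pi B\ge-\cot(\pi/A).
\]
In the notation (\ref{defh}), this says that $h(A)\ge0$, that is, $A\ge a$. If $B\ge2/3$, then $B>1/a$. If $B<2/3$, then $\frac32<1/B\le A<2$, and
\[
-\cot(\pi/B)\le-\cot\pi A\le-B\cot\pi B .
\]
This says that $h(1/B)\le0$, so again $B\ge1/a$.

By the first assertion of Lemma \ref{hopf}, both $Q(w)/w^{1/a}$ and $F(w)/w^{a-1}$ are nondecreasing. If $P<0$ on $(0,\infty)$, then $w_0=0$, and $-P(w)/w^a=(w-w_1)F(w)/w^{a-1}$ is nondecreasing.
\end{proof}

\section{Arguments close to $\pi/2$}\label{sec5}

We now deal with the case left out in Proposition \ref{estimate}.

\begin{proposition}\label{small}
Suppose that $\inf c_+=0$. Then $\rho_+(x)/t^{3/2}$ and $\rho_-(z)/s^{1/2}$ have finite positive limits as $t\to0$.
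\end{proposition}

In this section, $K$ denotes constants that depend only on $\lambda$.

\begin{lemma}\label{logder}
For $0<t\le b_+/2$,
\[
\frac{d}{d\log t}\log\frac{m_+(x)}{b_+^2-x^2}\le Kc_-,\qquad 0\le\frac{d}{d\log s}\log m_-(z)\le Kc_- .
\]
\end{lemma}

\begin{proof}
For the first bound, use the variable $v=b_+^2-x^2$. The function $N(v)=-xR(x)$ is convex, and $N'(v)=\frac12(R(x)/x+R'(x))$. Up to an affine function, $N(v)=-\int\min(v,r)N''(r)\,dr$. Let $v'=b_+^2-x'^2$ and
\[
k_r(v)=\int\frac{\min(v,r)-\min(v',r)}{v-v'}\,\alpha_{b_+}(dx').
\]
The symmetrized form of (\ref{m+}) and Proposition \ref{critical} give
\[
m_+=gv+\kappa\int\big(k_r(v)-k_r(0)\big)N''(r)\,dr .
\]
The integrand defining $k_r$ is nonnegative and nonincreasing in $v$, and it is concave on $[0,r]$. The same properties hold for $k_r$, and $k_r(0)\le K\sqrt r$. So $vk_r'(v)-k_r(v)+k_r(0)$ is at most $0$ if $r>v$, and at most $K\sqrt v$ if $r<v$. It follows that
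\[
v\,\frac{dm_+}{dv}-m_+\le K\sqrt v\,\big(N'(v)-N'(0)\big)\le K\sqrt v\,\big(t+R'(x)\big).
\]
By convexity and the H\"older continuity of $S$, we have $R'(x)\ge s/t\ge t/K$. Moreover,
\[
R'(x)=\frac{\rho_+(x)}{\rho_-(z)}=\frac{m_+\sqrt v}{2\pi\rho_-(z)} .
\]
Hence $v\,dm_+/dv-m_+\le Km_+t/\rho_-(z)$, and the first bound follows.

For the second bound, put $v=1-z^2/b_-^2$. By (\ref{density}),
\[
m_-=1-\sum_jp_j\int_0^1\big(1-(1-r^2)v\big)^{j-1}dr,\qquad 0\le p_j\le K\sqrt j\,\sigma_{2j-1}b_-^{2j-1}.
\]
Applying $-v\,d/dv$ to the $j$th integral gives a nonnegative number, which is at most $K\min(jv,(jv)^{-1})$. Therefore
\[
0\le v\,\frac{dm_-}{dv}\le\frac K{\sqrt v}\sum_j\sigma_{2j-1}b_-^{2j-1}\min(jv,1)\le\frac K{\sqrt v}\big(S(b_-)-S(z)\big)=\frac{Kt}{\sqrt v}.
\]
Dividing by $m_-$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Let $e_+=d\log\rho_+/d\log t$ and $e_-=d\log\rho_-/d\log s$. By Lemma \ref{logder}, there are $K$ and $t_0\in(0,b_+/2]$ such that, for $t\le t_0$,
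\[
e_+\le1.5+Kc_-,\qquad 0.49\le e_-\le0.5+Kc_- .
\]
Denote derivatives with respect to $\log t$ by primes. From (\ref{defc}) and (\ref{chi}),
\[
(\log c_+)'=\chi-e_+,\qquad(\log c_-)'=1-\chi e_-,\qquad(\log\chi)'=1+e_+-\chi(1+e_-).
\]

Let $\varepsilon=0.01/K$. We claim that $c_+\le\varepsilon$ implies $\chi<1.8$, whenever $t\le t_0$. Suppose instead that $c_+\le\varepsilon$ and $\chi\ge1.8$ at some such point. Then $Kc_-\le0.01\chi$, so that
\[
(\log c_+)'\ge0.99\chi-1.5>0,\qquad(\log\chi)'\le2.5-1.48\chi\le-0.09\chi .
\]
Both conditions therefore persist as $t$ decreases to $0$, and $(1/\chi)'\ge0.09$ throughout. This would make $1/\chi$ negative for small $t$, which proves the claim.

By assumption, there is a point $t\le t_0$ where $c_+\le\varepsilon/2$, and so $c_-\le\varepsilon$ at this point. Whenever $c_-\le\varepsilon$, we have $c_+\le\varepsilon$, hence
\[
(\log c_-)'\ge1-1.8\times0.51>0.08 .
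\]
It follows that $\chi<1.8$ for all smaller $t$, and that $c_-=O(t^{0.08})$. Thus $c_-$ is integrable near the endpoint with respect to both $d\log t$ and $d\log s$. By Lemma \ref{logder}, $m_-(z)$ has a positive limit, and $m_+(x)/(b_+^2-x^2)$ has a limit in $(0,\infty]$. The latter limit is at most $g$, by (\ref{upper}).
\end{proof}

\section{Proof of the main result}\label{sec6}

We first record a Tauberian lemma, which transfers information from the positive axis to the supports.

\begin{lemma}\label{tauber}
Let $(f,\rho,b)$ be $(P,\rho_+,b_+)$ or $(Q,\rho_-,b_-)$. Suppose that $f(r)/r^\beta\to c\in\R$ as $r\downarrow0$, for some $\beta\in(0,2)$. Then
\[
\frac{\Re f(-r)}{r^\beta}\to c\cos\pi\beta,\qquad \frac{\rho([b-r,b])}{r^{1+\beta}}\to\frac{c\sin\pi\beta}{2\pi(1+\beta)} .
\]
\end{lemma}

\begin{proof}
Let $\mu$ be the image of $\rho$ under $x\mapsto b-x$. We have $f(0)=0$, and also $f'(0+)=0$ if $\beta>1$. So for small $w$,
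\[
\frac{f(w)}w=O(1)+2\int\frac{\mu(dy)}{y(y+w)}\ \text{ if }\beta\le1,\qquad
\frac{f(w)}{w^2}=O(1)-2\int\frac{\mu(dy)}{y^2(y+w)}\ \text{ if }\beta>1 .
\]
In both cases, the assumption gives $\mu([0,r])=O(r^{1+\beta})$. Since $|y+w|\ge(y+|w|)\cos(\frac12\arg w)$, it also gives $|f(w)|\le K|w|^\beta/\cos(\frac12\arg w)$.

By Vitali's theorem, $r^{-\beta}f(rw)\to cw^\beta$ locally uniformly off the negative axis. Near compact subsets of this axis, these functions are uniformly $O(1/\Im w)$. Their second primitives thus converge uniformly up to the axis, so their boundary values converge as distributions. The real parts of the boundary values are monotone, by (\ref{bv}), so they converge pointwise. The imaginary parts are positive measures, so they converge vaguely. The bound on $\mu([0,r])$ shows that no mass is lost at $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If a symmetric measure $\rho$ on $[-b,b]$ satisfies $\rho([b-r,b])\sim cr^\theta$, then its even moments are equivalent to $2c\,\Gamma(1+\theta)\,b^{k+\theta}k^{-\theta}$. So we only need to find the behavior of $\rho_\pm$ near $b_\pm$.

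We have seen that $0$ is of type (I). Let $\lambda>0$. By Proposition \ref{critical}, $P'(0+)$ is finite. Lemma \ref{tauber} with $\beta=1$ gives $P'(0+)=\kappa R'(b_+)\ge0$. We distinguish three cases.

\emph{Case 1: $P'(0+)>0$.} Then $S'(b_-)<\infty$, so $s$ and $t$ are comparable and $\rho_-(z)=O(s^{3/2})$. Since $m_-$ is concave in $z^2$ and vanishes at $b_-$, the ratio $m_-(z)/(b_-^2-z^2)$ is nondecreasing in $|z|$. It has a finite positive limit at $b_-$. So both densities are equivalent to positive multiples of $t^{3/2}$, and $\lambda$ is of type (III). Note that $\inf c_+>0$ in this case.

\emph{Case 2: $P'(0+)=0$ and $\inf c_+=0$.} By Proposition \ref{small}, $\lambda$ is of type (I).

\emph{Case 3: $P'(0+)=0$ and $\inf c_+>0$.} By concavity, $P<0$ on $(0,\infty)$. Proposition \ref{estimate} shows that the limits
\[
p=\lim_{w\downarrow0}\frac{-P(w)}{w^a},\qquad q=\lim_{w\downarrow0}\frac{Q(w)}{w^{1/a}}
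\]
exist in $[0,\infty)$. By Lemma \ref{tauber} and (\ref{bv}),
\[
\frac{\kappa s}{t^a}\to p\cos\pi a,\qquad\frac{\kappa t}{s^{1/a}}\to-q\cos(\pi/a).
\]
The first ratio times the $a$th power of the second is the constant $\kappa^{1+a}$. Hence $p>0$ and $q>0$. The second assertion of Lemma \ref{tauber} now shows that $\lambda$ is of type (II).

It remains to locate the three types. By concavity, $\lambda>0$ is of type (III) if and only if $P(w)>0$ for some $w>0$. This is an open condition, by Lemma \ref{continuity}. From (\ref{defPQ}) and (\ref{gb}),
\[
P'(0+)>1+\kappa-3gb_+^2>\kappa-5,
\]
so every $\lambda\ge10$ is of type (III).

If $\lambda$ is of type (II) or (III), Proposition \ref{estimate} applies. With $\mu$ as in the proof of Lemma \ref{tauber}, we have $Q(r)\ge2r\int\mu(dy)/(y(y+r))$. Hence, for $0<r\le1$,
\[
\rho_-([b_--r,b_-])\le rQ(r)\le Q(1)\,r^{1+1/a}.
\]
By (\ref{PQbounds}), $Q(1)$ is locally bounded in $\lambda$. By Lemma \ref{continuity}, a bound of this form thus holds at any limit of such values of $\lambda$. Since $1+1/a>3/2$, this limit is not of type (I). So the values of type (I) form an open subset of $[0,\infty)$.

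Finally, $[0,\infty)$ is connected, so it is not the union of two disjoint nonempty open sets. The values of type (II) therefore form a nonempty closed set, which is contained in $(0,10)$.
\end{proof}

\section{Problems}\label{sec7}

The statements in this section are conjectures.

We expect that there is exactly one value $\lambda_c$ of type (II), with type (I) below $\lambda_c$ and type (III) above it. A proof would seem to require a comparison between solutions of (\ref{EL}) for different values of $\lambda$.

The disk partition function of Liouville quantum gravity with parameter $\gamma$, with one marked boundary point, has exponent $1+4/\gamma^2$. This suggests that the scaling limit at $\lambda_c$ is Liouville quantum gravity with $\gamma^2=4/a\approx2.523$, corresponding to matter with central charge
\[
13-6\,(a+1/a)\approx-0.297 .
\]
The exponent $\theta_-=1+1/a$ is then the one attached to the dual parameter $4/\gamma$. One should also have $[g^n]W_2^+\sim Cg_c^{-n}n^{-1-a}$. Proving this requires control of (\ref{EL}) as $g\uparrow g_c$, which our estimates do not give. It would be interesting to identify a conformal field theory with this central charge, and to find it in the same model on a regular lattice.

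For values of type (I) or (III), the maps with $n$ vertices, equipped with the graph distance multiplied by $n^{-1/4}$, should converge to a multiple of the Brownian map. The method of \cite{LG} starts from a bijection with labeled trees, and we know of no such bijection for the present model when $\lambda>0$.

Finally, the arguments of Section \ref{sec2} adapt to other even degrees. The degree $4$ matters mainly in Section \ref{sec4}, where two real zeros of $P$ suffice to produce a Pick function. We expect the same exponent $a$ for $2p$-regular maps, for every $p\ge2$.

\begin{thebibliography}{99}

\bibitem{AA1} L. Addario-Berry and M. Albenque. The scaling limit of random simple triangulations and random simple quadrangulations. \emph{Ann. Probab.} \textbf{45} (2017).

\bibitem{AA2} L. Addario-Berry and M. Albenque. Convergence of non-bipartite maps via symmetrization of labeled trees. \emph{Ann. H. Lebesgue} \textbf{4} (2021).

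\bibitem{AB} J. Ambj\o rn and T. Budd. Multi-point functions of weighted cubic maps. \emph{Ann. Inst. Henri Poincar\'e D} \textbf{3} (2016).

\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet. Transport maps for $\beta$-matrix models and universality. \emph{Comm. Math. Phys.} \textbf{338} (2015).

\bibitem{BMRU} I. Bieche, R. Maynard, R. Rammal and J.-P. Uhry. On the ground states of the frustration model of a spin glass by a matching method of graph theory. \emph{J. Phys. A} \textbf{13} (1980).

\bibitem{BBG} G. Borot, J. Bouttier and E. Guitter. A recursive approach to the $O(n)$ model on random maps via nested loops. \emph{J. Phys. A} \textbf{45} (2012).

\bibitem{BDG} J. Bouttier, P. Di Francesco and E. Guitter. Planar maps as labeled mobiles. \emph{Electron. J. Combin.} \textbf{11} (2004).

\bibitem{Cu} N. Curien. \emph{Peeling Random Planar Maps}. Lecture Notes in Math. \textbf{2335}, Springer, 2023.

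\bibitem{CLG} N. Curien and J.-F. Le Gall. First-passage percolation and local modifications of distances in random triangulations. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{52} (2019).

\bibitem{EJ} J. Edmonds and E. L. Johnson. Matching, Euler tours and the Chinese postman. \emph{Math. Programming} \textbf{5} (1973).

\bibitem{FNS} \'E. Fusy, E. Narmanli and G. Schaeffer. On the enumeration of plane bipolar posets and transversal structures. \emph{European J. Combin.} \textbf{116} (2024).

\bibitem{Ko} I. K. Kostov. $O(n)$ vector model on a planar random lattice: spectrum of anomalous dimensions. \emph{Modern Phys. Lett. A} \textbf{4} (1989).

\bibitem{LG} J.-F. Le Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} \textbf{41} (2013).

\bibitem{LGM} J.-F. Le Gall and G. Miermont. Scaling limits of random planar maps with large faces. \emph{Ann. Probab.} \textbf{39} (2011).

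\bibitem{Mar} C. Marzouk. On scaling limits of random trees and maps with a prescribed degree sequence. \emph{Ann. H. Lebesgue} \textbf{5} (2022).

\bibitem{Mat} A. Matytsin. Edge singularity in ``induced QCD''. arXiv:hep-th/9404096.

\bibitem{MH} O. Melchert and A. K. Hartmann. Negative-weight percolation. \emph{New J. Phys.} \textbf{10} (2008). arXiv:0711.4069.

\bibitem{Mi} G. Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} \textbf{210} (2013).

\bibitem{Mig} A. A. Migdal. Exact solution of induced lattice gauge theory at large $N$. arXiv:hep-lat/9206002.

\bibitem{Se} A. Seb\H o. Undirected distances and the postman-structure of graphs. \emph{J. Combin. Theory Ser. B} \textbf{49} (1990).

\end{thebibliography}

\end{document}
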